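\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ls}{L^2_{\mathrm{sym}}}

\begin{document}
\title[Ground states for sums of fractional Laplacians]{A Griffiths inequality and uniqueness of ground states\\ for sums of fractional Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a correlation inequality of Griffiths type for the Feynman--Kac measures of
$$A=(-\Delta_{x_1})^{s_1}+\dots+(-\Delta_{x_k})^{s_k},\qquad x_i\in\R^{N_i},\quad s_i\in(0,1].$$
It yields a substitute, in several variables, for Sturm's theorem on the second eigenfunction of $A-V$. As an application, we show that the ground state of
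$$AQ+Q=Q^p$$
is nondegenerate and unique up to translation for every real subcritical exponent $p\ge k\ge2$. If $p=k$ or $p\ge k+1$, every positive solution of finite energy is a ground state. No block of variables needs to be local or one-dimensional. This carries the theorems of Frank, Lenzmann and Silvestre \cite{FLS} over to nonlocal equations whose solutions are not radial.
\end{abstract}
\maketitle

\section{Introduction and Overview on Main Results}

Uniqueness proofs for solitary waves usually begin by reducing the problem to one radial variable. For the Laplacian this gives an ODE. For the fractional Laplacian, Frank, Lenzmann and Silvestre \cite{FLS} replaced ODE methods by an analysis of the Caffarelli--Silvestre extension, which for radial functions is a local problem in a quarter plane. In both cases the decisive fact is that a second radial eigenfunction has exactly one change of sign.

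This reduction is lost when the dispersion depends on the direction. We study the operator
\begin{equation}\label{eq:A}
A=\sum_{i=1}^k(-\Delta_{x_i})^{s_i}\quad\text{on}\quad\R^N=\R^{N_1}\times\dots\times\R^{N_k},\qquad s_i\in(0,1].
\end{equation}
Its solitary waves depend on the $k$ radii $|x_1|,\dots,|x_k|$ separately. The nodal set of an eigenfunction then has no reason to be a level set of the wave, so counting nodal domains no longer settles anything. We replace the count by a correlation inequality. The results are as follows.

\subsection*{Uniqueness of Nonlinear Ground States without Radial Symmetry}
We prove that the ground state of
\begin{equation}\label{eq:Q}
AQ+Q=Q^p\quad\text{in }\R^N
\end{equation}
is unique and nondegenerate for all real subcritical $p\ge k\ge2$. This determines the optimizers of the associated anisotropic Gagliardo--Nirenberg inequality. Examples are $|D_x|+|D_y|$ on $\R^2$ with $2\le p<3$, and the operators $|D_x|^{\alpha}-\Delta_y$ of Benjamin--Ono--Zakharov--Kuznetsov and half-wave Schr\"odinger type. Non-integer exponents matter here, because the mass-critical exponent is in general not an integer.

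\subsection*{Removal of the Morse Index Assumption}
As in \cite{FLS}, a ground state is a positive solution of Morse index one. For $p=k$ and for $p\ge k+1$ we show that every positive solution has this index.

\subsection*{A Sturm Theorem in Several Variables}
Call a product of centered balls a \emph{box}. Suppose that a potential well, built by superposing boxes, is deepened by adding more boxes. We show that the old ground state is not orthogonal to the second symmetric eigenspace of the new operator. Both nonlinear results follow, because scaling would force exactly this orthogonality.

\subsection*{Sketch of Main Ideas}
There are three steps.
\begin{itemize}
\item \emph{An order on cumulative masses.} We compare radially decreasing functions through the ratio of their integrals over balls. Monotonicity of this ratio survives the fractional heat flow and multiplication by decreasing weights.
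\item \emph{The FKG inequality.} Expanding a Feynman--Kac weight produces a random set of box constraints. By the first step its law satisfies the FKG lattice condition. This condition is stable under products, which is why the number of blocks plays no role.
\item \emph{Long times.} The leading term of a time correlation is governed by the second eigenspace. The sign of the correlation thus becomes the sign of a scalar product.
\end{itemize}

\subsection*{Review of Known Results}
\subsubsection*{Nonlinear Case}
For $-\Delta$, uniqueness is due to Kwong \cite{Kw}. For $(-\Delta)^s$, ground states were treated by Frank and Lenzmann \cite{FL} on the line and in \cite{FLS} in all dimensions. For results on the line without an index assumption, see \cite{FW,JZZ}.

For the planar operator $|D_x|-\partial_y^2$, existence, symmetry and stability properties of solitary waves are studied in \cite{EPB,BIK}, and the sharp constant in \cite{EP}. The closest earlier work is that of Gou, Hajaiej and Stefanov \cite{GHS}, who adapt the continuation method of \cite{FL,FLS} to $-\partial_x^2+(-\partial_y^2)^s$. To my knowledge, their uniqueness statements assume nondegeneracy or are perturbative.

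The continuation argument in Section \ref{sec:unique}, including its logarithmic a-priori bound, is taken from \cite{FLS}. So is the use of scaling to show that the kernel is orthogonal to $Q$. Moving planes are used in the integral form of \cite{CLO}.

\subsubsection*{Linear Case}
The radial oscillation theorem for $(-\Delta)^s$ is \cite[Theorem 2]{FLS}. Total positivity was applied to the spectral theory of solitary waves by Albert \cite{Al}. Primitives and preservation of monotonicity are used for a radial fourth-order equation in \cite{AA}.

Theorem \ref{thm:grif} is modeled on Griffiths' second inequality \cite{Gr} and relies on the FKG inequality \cite{FKG}. When all $s_i=1$, it can be derived from the total positivity of diffusion kernels \cite{KM,KR}. For $s_i<1$ the radial heat kernel is not totally positive, and Lemma \ref{lem:order} takes the place of that property. The order used there is the reversed hazard rate order of \cite{SS}. Other correlation inequalities for stable and L\'evy processes can be found in \cite{KMS,Le}.

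\subsection*{Limitations}
The linear results hold for every $k$, but the nonlinear results fall short of the full subcritical range. The method needs $Q^{p-1}$ to be a superposition of boxes, and I can prove this only when the relevant derivatives of $t^{p-1}$ are nonnegative. Exponents $1<p<k$ are not treated, and the condition $k\le p<p_*$ below can hold only for $k\le3$. For $k<p<k+1$, positive solutions of higher Morse index are not excluded.

\subsection*{Plan of the Paper}
Sections \ref{sec:lin} and \ref{sec:nonlin} state the results. The linear theorems are proved in Sections \ref{sec:grif} and \ref{sec:sturm}, and the nonlinear ones in Sections \ref{sec:nondeg} and \ref{sec:unique}. The appendix establishes the basic properties of positive solutions.

\subsection*{Notation and Conventions}
We write $z=(x_1,\dots,x_k)$. A function is \emph{block radial} if it depends only on $|x_1|,\dots,|x_k|$, and \emph{block decreasing} if it is also nonnegative and non-increasing in each $|x_i|$. The subscript ``sym'' indicates block radial functions, and $(\cdot,\cdot)$ is the $L^2$ pairing. We put
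$$m(\xi)=1+\sum_i|\xi_i|^{2s_i},\qquad \|u\|_{\cH}^2=\int m|\hat u|^2,\qquad G=(A+1)^{-1},\qquad D=\sum_i\frac{N_i}{s_i}.$$
Since $|\{m<t\}|\le Ct^{D/2}$, the Hausdorff--Young and H\"older inequalities show that the Fourier multiplier
\begin{equation}\label{eq:sob}
m^{-\theta/2}:L^2\to L^q\quad\text{is bounded if}\quad 0\le\tfrac12-\tfrac1q<\tfrac\theta D .
\end{equation}
By subordination, the kernel of $e^{-t(-\Delta)^s}$ is a mixture of centered Gaussians. It is bounded, positive and strictly radially decreasing. The kernel of $e^{-tA}$ is a product of $k$ such kernels.

\section{Linear Main Results}\label{sec:lin}

Let $k\ge1$. For $a\in(0,\infty)^k$ put $B_a=\{z:|x_i|<a_i\text{ for all }i\}$. Let $X_t$ be the L\'evy process with generator $-A$ and $X_0=0$. Its $k$ components are independent.

A \emph{box event} is an event $\{X_t\in B_a\}$ with $t>0$. A \emph{box functional} is a random variable
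$$U=\int\one\{X_t\in B_a\}\,\varpi(dt,da),$$
where $\varpi$ is a finite positive measure on $(0,\infty)\times(0,\infty)^k$. Given a box event $E_0$, we write
$$\langle F\rangle_U=\frac{\mathbb E[Fe^U\one_{E_0}]}{\mathbb E[e^U\one_{E_0}]}.$$

\begin{thm}\label{thm:grif}
For all box functionals $U,F,F'$,
$$\langle FF'\rangle_U\ge\langle F\rangle_U\langle F'\rangle_U\qquad\text{and}\qquad\langle F\rangle_{U+F'}\ge\langle F\rangle_U .$$
\end{thm}

\begin{definition}
A \emph{box mixture} is a function $V=\int\one_{B_a}\,\nu(da)$, where $\nu$ is a finite positive measure on $(0,\infty)^k$. It is \emph{strict} if $\nu$ charges every nonempty open set.
\end{definition}

A box mixture $V$ is bounded and tends to zero at infinity, so the negative spectrum of $A-V$ is discrete. The semigroup of $A-V$ improves positivity. Hence the lowest negative eigenvalue, if there is one, is simple. Its eigenfunction, called the ground state of $A-V$, is positive and block radial, and no other eigenfunction is positive.

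\begin{thm}\label{thm:sturm}
Let $V_0$ be a box mixture such that $A-V_0$ has a negative eigenvalue, and let $u>0$ be its ground state. Let $V_1$ be a strict box mixture. Suppose that the two lowest eigenvalues of
$$H=A-V_0-V_1\quad\text{on }\Ls$$
satisfy $e_1<e_2<0$, and let $\psi>0$ be the ground state of $H$. Then there is $\phi\in\Ls$ with $H\phi=e_2\phi$ such that
$$\int_{B_a}\psi\phi\ge0\quad\text{for all }a,\qquad\text{and}\qquad(\phi,u)<0 .$$
\end{thm}

\noindent\emph{Remark.} For $k=1$, the first inequality is the integrated form of the statement that $\phi$ changes sign once, from plus to minus. We neither claim nor need that $e_2$ is simple.

\section{Nonlinear Main Results}\label{sec:nonlin}

Throughout the nonlinear part we assume
\begin{equation}\label{eq:p}
k\ge2,\qquad k\le p<p_*:=\frac{D+2}{D-2},
\end{equation}
with $p_*=\infty$ if $D=2$. The upper bound says that $\frac12-\frac1{p+1}<\frac1D$.

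A \emph{positive solution} is a weak solution $Q\in\cH$ of \eqref{eq:Q} with $Q\ge0$ and $Q\not\equiv0$. We set
$$L_+=A+1-pQ^{p-1},\qquad Q_\lambda=\lambda^{\frac1{p-1}}\,Q\circ\delta_\lambda,\qquad\delta_\lambda z=\big(\lambda^{\frac1{2s_1}}x_1,\dots,\lambda^{\frac1{2s_k}}x_k\big).$$
Then
\begin{equation}\label{eq:scale}
(A+\lambda)Q_\lambda=Q_\lambda^p\qquad(\lambda>0).
\end{equation}
Since $(Q,L_+Q)<0$, the operator $L_+$ has a negative eigenvalue.

\begin{definition}
A positive solution is a \emph{ground state solution} if $L_+$ has only one negative eigenvalue on $L^2(\R^N)$, counted with multiplicity.
\end{definition}

The following facts are proved in the appendix.

\begin{prop}\label{prop:Q}
The quotient $\|u\|_{\cH}/\|u\|_{p+1}$ has a minimizer, and every nonnegative minimizer is a multiple of a ground state solution. Every positive solution $Q$ has the following properties after a translation.
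\begin{enumerate}
\item[(i)] $Q$ is continuous, strictly positive and block decreasing. It tends to zero at infinity and belongs to $H^k(\R^N)$.
\item[(ii)] Let $e$ be a unit vector in one of the blocks $\R^{N_i}$. On functions that are odd under reflection in $e^\perp$, the operator $L_+$ is nonnegative and its kernel is spanned by $\partial_eQ$.
\item[(iii)] Let $\Phi$ be continuous on $[0,\infty)^2$ and smooth in the interior, with $\Phi(0,0)=0$. Suppose that in the interior all its partial derivatives of orders $1,\dots,k$ are nonnegative and $\nabla\Phi\neq0$. Then $\Phi(Q,Q_\lambda)$ is a strict box mixture for every $\lambda>0$.
\end{enumerate}
\end{prop}

\begin{thm}[Nondegeneracy]\label{thm:nondeg}
Assume \eqref{eq:p}. For every ground state solution $Q$,
$$\ker L_+=\operatorname{span}\{\partial_{z_1}Q,\dots,\partial_{z_N}Q\}.$$
\end{thm}

\begin{thm}[Uniqueness]\label{thm:unique}
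Assume \eqref{eq:p}. Up to translation, \eqref{eq:Q} has exactly one ground state solution.
\end{thm}

\begin{thm}[All positive solutions]\label{thm:all}
Assume \eqref{eq:p}, and let $p=k$ or $p\ge k+1$. Then every positive solution is a ground state solution. In particular, it is nondegenerate and unique up to translation.
\end{thm}

\begin{cor}
Assume \eqref{eq:p} and let $\beta_i=\frac{N_i(p-1)}{2s_i}$. The optimizers of
$$\int|u|^{p+1}\le C_{\mathrm{opt}}\,\|u\|_2^{\,p+1-\sum\beta_i}\prod_{i=1}^k\|(-\Delta_{x_i})^{s_i/2}u\|_2^{\beta_i}$$
are exactly the translates of $c\,Q(\lambda_1x_1,\dots,\lambda_kx_k)$, where $Q$ is the ground state solution, $c\in\mathbb C\setminus\{0\}$ and $\lambda_i>0$.
\end{cor}

\begin{proof}
Minimizing $\|u\|_{\cH}/\|u\|_{p+1}$ over the $k$ separate dilations of $u$ gives a constant times a power of the Gagliardo--Nirenberg quotient. So the optimizers are the dilates of the minimizers of $\|u\|_{\cH}/\|u\|_{p+1}$.

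If $u$ is such a minimizer, so is $|u|$. By Proposition \ref{prop:Q} and Theorem \ref{thm:unique}, we may assume $|u|=Q$. The Euler--Lagrange equation reads $(A-Q^{p-1})u=-u$. Since $Q$ is the ground state of $A-Q^{p-1}$, it follows that $u=cQ$.
\end{proof}

\section{Proof of Theorem \ref{thm:grif}}\label{sec:grif}

\subsection{Preliminaries}
We first work in a single block $\R^n$. Let $\mathcal M$ be the set of nonzero, nonnegative, radially non-increasing functions in $L^1\cap L^\infty(\R^n)$. It is preserved by convolution with radially decreasing integrable kernels. For radial $f$ put
$$M_f(r)=\int_{|x|<r}f .$$
For $f,g\in\mathcal M$ we write $f\preceq g$ if $M_f/M_g$ is non-increasing on $(0,\infty)$. Each of the following is equivalent to $f\preceq g$:
\begin{gather}
fM_g\le gM_f\quad\text{a.e.};\label{eq:wr}\\
\text{there are no $c>0$ and $r_1<r_2$ with }M_{f-cg}(r_1)<0<M_{f-cg}(r_2).\label{eq:sc}
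\end{gather}

\begin{lemma}\label{lem:order}
Let $f,g\in\mathcal M$ and $f\preceq g$.
\beg, $H_\lambda$ has a second eigenvalue $-1$ and the conclusion follows.
\end{lemma}
\end{document}

The LaTeX source above breaks off inside Lemma 4.1. Everything from `\begin{lemma}\label{lem:order}` to the end is replaced by the following.

\begin{lemma}\label{lem:order}
Let $f,g\in\mathcal M$ and $f\preceq g$.
\begin{enumerate}
\item[(i)] If $h\not\equiv0$ is bounded, nonnegative and radially non-increasing, then $hf\preceq hg$.
\item[(ii)] If $t>0$ and $0<s\le1$, then $e^{-t(-\Delta)^s}f\preceq e^{-t(-\Delta)^s}g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix a radius $r$ at which \eqref{eq:wr} holds. If $g(r)=0$, then $f(r)=0$ and there is nothing to check. Otherwise put $c=f(r)/g(r)$. Then $M_f/M_g\ge c$ at $r$, hence on $(0,r]$. The function $h\one_{\{|x|<r\}}$ is a superposition of indicators of balls of radius at most $r$. Therefore $M_{hf}(r)\ge cM_{hg}(r)$, which gives \eqref{eq:wr} for $hf$ and $hg$.

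(ii) Let $\mu>0$ and $R=R_\mu=(\mu-\Delta)^{-1}$.

\emph{Step 1. We have $Rf\preceq Rg$.} Let $c>0$ and $d=f-cg$, and put $M=M_d$ and $Y=M_{Rd}$. Since $Rd\in C^1$, the function $Y$ is of class $C^2$. Integrating $(\mu-\Delta)Rd=d$ over balls gives
$$-Y''+\frac{n-1}rY'+\mu Y=M,\qquad Y(0)=0,\qquad\mu Y(\infty)=M(\infty).$$
Suppose that $Y(r_1)<0<Y(r_2)$ with $r_1<r_2$, and choose a zero $r_0\in(r_1,r_2)$ of $Y$. On $[0,r_0]$ the function $Y$ has a negative interior minimum, where $M<0$. On $[r_0,\infty]$ it has a positive maximum, possibly at infinity, where $M>0$. This contradicts \eqref{eq:sc}.

\emph{Step 2. For almost every $r$,}
\begin{equation}\label{eq:cross}
fM_{Rg}+(Rf)M_g-gM_{Rf}-(Rg)M_f\le0 .
\end{equation}
Fix $r$ at which \eqref{eq:wr} holds, and put $c=M_f(r)/M_g(r)$, $d=f-cg$ and $M=M_d$. Then $f(r)\le cg(r)$, and
$$M\ge0\text{ on }[0,r],\qquad M(r)=0,\qquad M\le0\text{ on }[r,\infty).$$
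The left side of \eqref{eq:cross} is at most
$$\Lambda(d):=M_g(r)\,(Rd)(r)-g(r)\,M_{Rd}(r).$$
Write $d=d_1+d_2$ with $d_1=d\,\one_{\{|x|<r\}}$. On radial functions,
$$(Rd)(\rho)=\int_{\R^n}I(\rho\wedge|x|)\,K(\rho\vee|x|)\,d(x)\,dx,$$
where $I$ and $K$ are the regular and the decaying positive radial solutions of $\Delta w=\mu w$, suitably normalized. Here $I$ increases and $K$ decreases to zero.

Integration by parts gives
$$(Rd_1)(r)=-K(r)\int_0^rI'M\,d\rho\le0 .$$
Moreover $M_{Rd_1}(r)=(d_1,R\one_{\{|x|<r\}})\ge0$, because $M_{d_1}\ge0$ and $R\one_{\{|x|<r\}}\in\mathcal M$. Hence $\Lambda(d_1)\le0$.

For $|x|\le r$ we have $Rd_2=\beta I$, where $\beta=-\int_r^\infty K'M\,d\rho\le0$. Therefore
$$\Lambda(d_2)=\beta\int_{|x|<r}\big(g(x)I(r)-g(r)I(|x|)\big)\,dx\le0,$$
since $g$ decreases and $I$ increases. This proves \eqref{eq:cross}.

\emph{Step 3. Conclusion.} Let $\eps>0$, and expand \eqref{eq:wr} for the pair $(1+\eps R)f$, $(1+\eps R)g$ in powers of $\eps$. The three coefficients have the required sign by the hypothesis, Step 2 and Step 1, respectively. So $1+\eps R$ preserves $\preceq$.

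The relation $\preceq$ is closed under $L^2$ limits in $\mathcal M$ and is unaffected by positive factors. Hence it is preserved by $e^{\eps R}=\lim_j(1+\eps R/j)^j$, and thus by finite products of operators $e^{-b(1-\mu R_\mu)}$ with $b,\mu>0$. Now
$$(-\Delta)^s=\frac{\sin\pi s}\pi\int_0^\infty(1-\mu R_\mu)\,\mu^{s-1}\,d\mu\quad(s<1),\qquad-\Delta=\lim_{\mu\to\infty}\mu(1-\mu R_\mu).$$
So the symbol of $e^{-t(-\Delta)^s}$ is a pointwise limit of symbols of such products, all bounded by one. The operators converge strongly on $L^2$, and (ii) follows.
\end{proof}

\subsection{The Lattice Condition}

\begin{lemma}\label{lem:lattice}
Let $S_t$ be the process on $\R^n$ with generator $-(-\Delta)^s$ and $S_0=0$. Fix $0<t_1<\dots<t_l$, and for $r\in(0,\infty]^l$ put
$$P(r)=\mathbb P\big(|S_{t_j}|<r_j\text{ for all }j\big).$$
Then $P(r\wedge r')\,P(r\vee r')\ge P(r)\,P(r')$.
\end{lemma}

\begin{proof}
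Since $P>0$, it suffices to show that $\log P$ has increasing differences in each pair of coordinates. The general inequality then follows by telescoping. So fix $i<j$ and all radii other than $r_i$ and $r_j$.

Let $g\in\mathcal M$ be the density of $S_{t_i}$ on the event that all earlier constraints hold. For $\rho<\rho'$ we have
$$g\one_{\{|x|<\rho\}}\preceq g\one_{\{|x|<\rho'\}},$$
because $M_g(r\wedge\rho)/M_g(r\wedge\rho')$ is non-increasing in $r$.

Evolve both functions to time $t_j$, imposing the constraints at the times strictly between $t_i$ and $t_j$. Then multiply by the probability $h(x)$ that the constraints after $t_j$ hold, given $S_{t_j}=x$. This function $h$ is radially non-increasing. By Lemma \ref{lem:order}, the resulting functions satisfy $f_\rho\preceq f_{\rho'}$. Since $P=M_{f_{r_i}}(r_j)$, the ratio $P|_{r_i=\rho}/P|_{r_i=\rho'}$ is non-increasing in $r_j$, as required.
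\end{proof}

\subsection{Completing the Proof of Theorem \ref{thm:grif}}
Let $\{E_j\}$ be a finite family of box events. For a set $\omega$ of indices put
$$Z(\omega)=\mathbb P\Big(E_0\cap\bigcap_{j\in\omega}E_j\Big)>0.$$
Let $r(\omega)$ list, for each block and each time that occurs in the family or in $E_0$, the smallest radius imposed by this intersection ($\infty$ if none). Then
$$r(\omega\cup\omega')=r(\omega)\wedge r(\omega'),\qquad r(\omega\cap\omega')\ge r(\omega)\vee r(\omega').$$
By independence, $Z$ is a product of $k$ factors as in Lemma \ref{lem:lattice}, each non-decreasing in the radii. Therefore
\begin{equation}\label{eq:Z}
Z(\omega\cup\omega')\,Z(\omega\cap\omega')\ge Z(\omega)\,Z(\omega').
\end{equation}

Suppose first that $U=\sum_{j=1}^lc_j\one_{E_j}$ with $c_j>0$. Then $e^U=\prod_j(1+(e^{c_j}-1)\one_{E_j})$. Consider the probability measure
$$\pi(\omega)=\mathrm{const}\cdot Z(\omega)\prod_{j\in\omega}(e^{c_j}-1),\qquad\omega\subset\{1,\dots,l\}.$$
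By \eqref{eq:Z} it satisfies $\pi(\omega\cup\omega')\pi(\omega\cap\omega')\ge\pi(\omega)\pi(\omega')$. The FKG inequality \cite{FKG} states that under this condition any two non-decreasing functions of $\omega$ have nonnegative covariance.

Let $E_\alpha,E_\beta$ be two further box events, with new indices, and put $q_\alpha(\omega)=Z(\omega\cup\{\alpha\})/Z(\omega)$. Define $q_\beta$ in the same way. By \eqref{eq:Z}, both functions are non-decreasing and
$$Z(\omega\cup\{\alpha,\beta\})\ge q_\alpha(\omega)\,q_\beta(\omega)\,Z(\omega).$$
Hence
$$\langle\one_{E_\alpha}\one_{E_\beta}\rangle_U\ge\pi(q_\alpha q_\beta)\ge\pi(q_\alpha)\,\pi(q_\beta)=\langle\one_{E_\alpha}\rangle_U\langle\one_{E_\beta}\rangle_U .$$
Integrating over $E_\alpha$ and $E_\beta$ gives the first inequality of the theorem for this $U$.

Now let $U$ be general, with total mass $|\varpi|>0$. Sample $l$ box events independently from $\varpi/|\varpi|$ and set $U_l=l^{-1}|\varpi|\sum_j\one_{E_j}$. The average of $\mathbb E|U_l-U|^2$ over the samples is at most $|\varpi|^2/l$. So for suitable samples $U_l\to U$ in $L^2$, with $0\le U_l\le|\varpi|$, and the inequality passes to the limit.

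Finally, $\frac d{d\theta}\langle F\rangle_{U+\theta F'}$ is the covariance of $F$ and $F'$ under $\langle\cdot\rangle_{U+\theta F'}$. This gives the second inequality. \hfill$\square$

\section{Proof of Theorem \ref{thm:sturm}}\label{sec:sturm}

Write $V=V_0+V_1$ and $H_0=A-V_0$, and normalize $\|\psi\|_2=1$. Let $\Pi$ be the orthogonal projection of $\Ls$ onto $\ker(H-e_2)$, and put
$$\phi_a=\Pi(\one_{B_a}\psi).$$
The map $a\mapsto\phi_a$ is continuous. The functions $\one_{B_a}\psi$ span a dense subspace of $\Ls$, so we can fix $a$ with $\phi_a\ne0$. We show that $\phi=\phi_a$ has the stated properties.

For $f\in\Ls$ with $f\ge0$ and $f\not\equiv0$, define
$$J_t(f)=\frac{(\one_{B_a}\psi,\,e^{-t(H-e_1)}f)}{(\psi,f)},\qquad J(f)=\frac{(\phi_a,f)}{(\psi,f)} .$$
By the spectral theorem,
\begin{equation}\label{eq:lim}
J(f)=\lim_{t\to\infty}e^{(e_2-e_1)t}\big(J_t(f)-J_t(\psi)\big).
\end{equation}

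\subsection{Comparison of Two Histories}

\begin{lemma}\label{lem:J}
For all $b\in(0,\infty)^k$ and $\eps>0$,
$$J\big((1+\one_{B_b})\psi\big)\ge0\qquad\text{and}\qquad J(e^{-\eps H_0}\psi)\ge J(u).$$
\end{lemma}

\begin{proof}
Fix $t>0$ and let $T>1+\eps$. We use Theorem \ref{thm:grif} with
$$E_0=\{X_{2T+t}\in B_a\},\qquad F=\one_{B_a}(X_{T+t}),\qquad U=U_j+\int_T^{2T+t}V(X_\tau)\,d\tau,$$
where $U_j$ is one of
\begin{align*}
U_1&=\int_1^TV(X_\tau)\,d\tau,&U_2&=U_1+(\log2)\one_{B_b}(X_T),\\
U_3&=\int_1^TV_0(X_\tau)\,d\tau,&U_4&=U_3+\int_1^{T-\eps}V_1(X_\tau)\,d\tau .
\end{align*}
Let $\rho\in\Ls$ be the density of $X_1$. The Feynman--Kac formula gives
$$\langle F\rangle_U=\frac{(e^{-TH}\one_{B_a},\,\one_{B_a}e^{-tH}f_j)}{(e^{-TH}\one_{B_a},\,e^{-tH}f_j)},$$
where
\begin{align*}
f_1&=e^{-(T-1)H}\rho,&f_2&=(1+\one_{B_b})f_1,\\
f_3&=e^{-(T-1)H_0}\rho,&f_4&=e^{-\eps H_0}e^{-(T-1-\eps)H}\rho .
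\end{align*}
Let $T\to\infty$. After normalization, $e^{-TH}\one_{B_a}$ converges in $L^2$ to $\psi$. The functions $f_1,\dots,f_4$ converge in the same sense to positive multiples of
$$\psi,\qquad(1+\one_{B_b})\psi,\qquad u,\qquad e^{-\eps H_0}\psi .$$
So $\langle F\rangle_U$ converges to the value of $J_t$ on these four functions.

Since $U_2-U_1$ and $U_4-U_3$ are box functionals, Theorem \ref{thm:grif} yields
$$J_t\big((1+\one_{B_b})\psi\big)\ge J_t(\psi),\qquad J_t(e^{-\eps H_0}\psi)\ge J_t(u).$$
Now apply \eqref{eq:lim}.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{thm:sturm}}
Since $(\phi_a,\psi)=0$, the first inequality of Lemma \ref{lem:J} says that
$$\int_{B_b}\psi\phi_a=(\phi_a,\phi_b)\ge0\qquad\text{for all }b .$$
This is the first assertion.

The function $b\mapsto(\phi_a,\phi_b)$ is continuous and positive at $b=a$, and the measure $\nu_1$ representing $V_1$ charges open sets. Hence
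$$(\phi_a,V_1\psi)=\int(\phi_a,\phi_b)\,\nu_1(db)>0 .$$
From $H_0\psi=(e_1+V_1)\psi$ we obtain
$$(\phi_a,e^{-\eps H_0}\psi)=-\eps(\phi_a,V_1\psi)+o(\eps)<0$$
for small $\eps>0$. The second inequality of Lemma \ref{lem:J} now gives $J(u)<0$, that is, $(\phi_a,u)<0$. \hfill$\square$

\section{Nondegeneracy of Ground States}\label{sec:nondeg}

Let $Q$ be a positive solution, translated as in Proposition \ref{prop:Q}. Since $p\ge k$, the first $k$ derivatives of $t^{p-1}$ are nonnegative. By Proposition \ref{prop:Q}(iii), each $Q_\lambda^{p-1}$ is a strict box mixture. By \eqref{eq:scale}, $Q_\lambda$ is the ground state of $A-Q_\lambda^{p-1}$, with eigenvalue $-\lambda$.

\subsection{The Non-Symmetric Sector}
Let $\phi$ be an eigenfunction of $L_+$ with eigenvalue at most zero, and suppose that it is orthogonal to all $\partial_{z_j}Q$. For a negative eigenvalue this is automatic. By Proposition \ref{prop:Q}(ii), the odd part of $\phi$ under any reflection in any block vanishes. So $\phi\in\Ls$. This has two consequences:
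\begin{itemize}
\item the Morse index of $L_+$ can be computed on $\Ls$;
\item $\ker L_+=\operatorname{span}\{\partial_{z_j}Q\}\oplus(\ker L_+\cap\Ls)$.
\end{itemize}

\subsection{The Symmetric Sector}

\begin{lemma}\label{lem:orth}
If $L_+\phi=0$, then $(\phi,Q)=0$.
\end{lemma}

\begin{proof}
The kernel of $G$ lies in $L^1\cap L^r$ for some $r>1$; see the appendix. Iterating $\phi=G(pQ^{p-1}\phi)$ shows that $\phi$ is bounded and uniformly continuous. In particular it tends to zero at infinity.

Let $\frac12<\lambda<1$ and $w=Q\circ\delta_\lambda$, so that $w\ge Q$. By \eqref{eq:scale},
$$L_+(Q_\lambda-Q)=(1-\lambda)Q_\lambda+\big[Q_\lambda^p-Q^p-pQ^{p-1}(Q_\lambda-Q)\big].$$
Since $p\ge2$, the bracket is bounded in absolute value by $C(w-Q)^2+C(1-\lambda)^2w^2$. Furthermore,
$$\int|\phi|(w-Q)^2\le\Big\|\phi\,\frac{w-Q}{w+Q}\Big\|_\infty\int(w^2-Q^2).$$
The last integral equals $(\lambda^{-D/2}-1)\|Q\|_2^2$. The supremum tends to zero as $\lambda\to1$, because the fraction is bounded by one and tends to zero locally uniformly.

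Pairing the equation with $\phi$ therefore gives $(1-\lambda)(\phi,Q_\lambda)=o(1-\lambda)$.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{thm:nondeg}}
Let $Q$ be a ground state solution, and suppose that $L_+$ has a nontrivial kernel in $\Ls$. Then $-1$ is the second eigenvalue of $A-pQ^{p-1}$ on $\Ls$. Apply Theorem \ref{thm:sturm} with
$$V_0=Q^{p-1},\qquad V_1=(p-1)Q^{p-1},\qquad u=Q.$$
It provides $\phi\in\ker L_+$ with $(\phi,Q)<0$, which contradicts Lemma \ref{lem:orth}. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:all}}
We show that an arbitrary positive solution $Q$ has Morse index one. Put $Q_0=0$, and for $0\le\lambda\le1$ consider the secant potential
$$W_\lambda=p\int_0^1\big(\tau Q+(1-\tau)Q_\lambda\big)^{p-1}d\tau .$$
It depends continuously on $\lambda$ in $L^\infty$, with $W_0=Q^{p-1}$ and $W_1=pQ^{p-1}$. Since $W_\lambda(Q-Q_\lambda)=Q^p-Q_\lambda^p$, equation \eqref{eq:scale} gives
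\begin{equation}\label{eq:sec}
(A+1-W_\lambda)(Q-Q_\lambda)=-(1-\lambda)Q_\lambda .
\end{equation}
The identity $\frac{a^p-b^p}{a-b}-b^{p-1}=a\,\frac{a^{p-1}-b^{p-1}}{a-b}$ shows that
$$W_\lambda-Q_\lambda^{p-1}=(p-1)\,Q\int_0^1\big(\tau Q+(1-\tau)Q_\lambda\big)^{p-2}d\tau .$$
If $p=k$ or $p\ge k+1$, the first $k$ derivatives of $t^{p-2}$ are nonnegative. By Proposition \ref{prop:Q}(iii), $W_\lambda-Q_\lambda^{p-1}$ is then a strict box mixture for $\lambda>0$.

Let $e(\lambda)$ be the second min-max value of $A-W_\lambda$ on $\Ls$. It is continuous in $\lambda$. We have $e(0)>-1$, because $-1$ is the simple lowest eigenvalue of $A-Q^{p-1}$.

Suppose that $e(\lambda)=-1$ for some $\lambda\in(0,1)$. By \eqref{eq:sec}, every second eigenfunction of $A-W_\lambda$ is orthogonal to $Q_\lambda$. This contradicts Theorem \ref{thm:sturm} with $V_0=Q_\lambda^{p-1}$ and $V_1=W_\lambda-V_0$.

Hence $e(1)\ge-1$, so $Q$ is a ground state solution. The remaining assertions follow from Theorems \ref{thm:nondeg} and \ref{thm:unique}. \hfill$\square$

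\section{Uniqueness of Ground States}\label{sec:unique}

Following \cite{FL,FLS}, we deform all orders to one. For $\tau\in[0,1]$, let $m_\tau$ and $G_\tau$ correspond to the orders $s_i+\tau(1-s_i)$. Condition \eqref{eq:p} holds for every $\tau$, and
\begin{equation}\label{eq:m}
m_0\le Cm_\tau,\qquad|\partial_\tau^jm_\tau|\le Cm_\tau(1+\log m_0)^j\quad(j=1,2).
\end{equation}
By \eqref{eq:sob} there is $\theta<1$ such that $m_0^{-\theta/2}$ maps $L^2$ to $L^{p+1}$. By duality it maps $L^{(p+1)/p}$ to $L^2$. By \eqref{eq:m}, the map $\tau\mapsto m_0^\theta/m_\tau$ is $C^1$ with values in $L^\infty$. Hence $\tau\mapsto G_\tau$ is $C^1$ with values in the bounded operators from $L^{(p+1)/p}$ to $L^{p+1}$.

\subsection{Construction of the Local Branch}
Let $\mathcal X=L^{p+1}_{\mathrm{sym}}$, with real scalars, and consider the $C^1$ map
$$\mathcal F:[0,1]\times\mathcal X\to\mathcal X,\qquad\mathcal F(\tau,u)=u-G_\tau(u_+^p).$$
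Its zeros with $u\ne0$ are the block radial positive solutions for the parameter $\tau$. These are block decreasing about the origin, since a function that is even about two different points is periodic.

Let $\mathcal S$ be the set of zeros $(\tau,u)$ for which $u$ is a ground state solution. By the Birman--Schwinger principle, this means that the second largest eigenvalue $\mu_2$ of the compact operator
$$p\,u^{(p-1)/2}\,G_\tau\,u^{(p-1)/2}\quad\text{on }\Ls$$
is at most one. By H\"older's inequality, this operator depends continuously in norm on $(\tau,u)$. By Theorem \ref{thm:nondeg}, $\mu_2<1$ on $\mathcal S$. So $\mathcal S$ is both open and closed among the nontrivial zeros of $\mathcal F$.

At a point of $\mathcal S$, the derivative $\partial_u\mathcal F=1-pG_\tau u^{p-1}$ is a compact perturbation of the identity, by local Rellich compactness. It is injective by Theorem \ref{thm:nondeg}, hence invertible. By the implicit function theorem, $\mathcal S$ is locally the graph of a $C^1$ map $\tau\mapsto u_\tau$.

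\subsection{A-Priori Bounds and Global Continuation}

\begin{lemma}\label{lem:branch}
Every point $(0,u_0)\in\mathcal S$ lies on a continuous branch $(\tau,u_\tau)\in\mathcal S$ defined for $0\le\tau\le1$.
\end{lemma}

\begin{proof}
Along a local branch put $M=\int u^{p+1}=\int m_\tau|\hat u|^2$. Since $m_\tau\hat u=\widehat{u^p}$, we have
\begin{equation}\label{eq:reg}
M\le\int m_0^{1-\theta}m_\tau|\hat u|^2\le C\int m_0^{-\theta}\,|\widehat{u^p}|^2\le CM^{\frac{2p}{p+1}} .
\end{equation}
In particular $M\ge c>0$.

Differentiate $u=G_\tau u^p$ in $\tau$ and pair the result with $u^p$. This gives
$$\frac{dM}{d\tau}=\frac{p+1}{p-1}\int(\partial_\tau m_\tau)|\hat u|^2 .$$
Jensen's inequality for the probability density $m_\tau|\hat u|^2/M$, together with \eqref{eq:reg}, yields
$$\int(\log m_0)\,m_\tau|\hat u|^2\le\frac M{1-\theta}\log\big(CM^{\frac{p-1}{p+1}}\big).$$
By \eqref{eq:m}, $dM/d\tau\le CM(1+|\log M|)$. Thus $M$ stays bounded, and the branch is bounded in $\cH$.

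By Lemma \ref{lem:compact} below, the branch is precompact in $\mathcal X$. At the right endpoint of its interval of definition it therefore has a limit point, which is a nontrivial zero of $\mathcal F$ and so belongs to $\mathcal S$. The local graph through this point extends the branch. Hence the branch reaches $\tau=1$.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{thm:unique}}
Existence is part of Proposition \ref{prop:Q}. Given two ground state solutions, translate both so that they are block radial, and follow their branches to $\tau=1$.

The endpoints are positive $H^1$ solutions of $-\Delta u+u=u^p$ with a maximum at the origin. Such a solution is radial \cite{GNN}, and the positive radial solution that tends to zero at infinity is unique \cite{Kw}. So the endpoints coincide.

The set of $\tau$ at which the two branches agree is closed. It is open because $\mathcal S$ is locally a graph. Hence it contains $\tau=0$. \hfill$\square$

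\appendix
\section{Existence and Properties of Positive Solutions}

\begin{lemma}\label{lem:compact}
A set of block decreasing functions that is bounded in $\cH$ is precompact in $L^{p+1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:sob} the set is bounded in $L^2\cap L^q$ for some $q>p+1$. By Rellich's theorem it is precompact in $L^{p+1}_{\mathrm{loc}}$. It remains to control the tails.

The Sobolev and H\"older inequalities in the variable $x_j$ give $\int_{|x_j|<\eta}u^2\le C\eta^\kappa$ for some $\kappa>0$. By interpolation, $\int_{|x_j|<\eta}u^{p+1}$ is uniformly small for small $\eta$.

On the set where all $|x_j|\ge\eta$, monotonicity gives $u(z)\le C\prod_i|x_i|^{-N_i/2}$, which tends to zero as $|z|\to\infty$. Together with the $L^2$ bound, this controls the rest of the tail.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Q}]
\emph{Existence.} We have $(u,Au)=\lim_{t\to0}t^{-1}(u,(1-e^{-tA})u)$. By Riesz' rearrangement inequality, this form does not increase if we pass to $|u|$ and then symmetrize in each block in turn. The result is block decreasing, because symmetrization preserves order. So Lemma \ref{lem:compact} provides a minimizer.

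A suitable multiple $Q$ of any nonnegative minimizer solves \eqref{eq:Q}. The second variation shows that $L_+\ge0$ on $\{Q^p\}^\perp$, so $Q$ is a ground state solution.

\emph{Regularity.} By scaling, the kernel of $e^{-tA}$ has $L^r$ norm $Ct^{-\frac D2(1-1/r)}$. Hence the kernel of $G=\int_0^\infty e^{-t}e^{-tA}dt$ is positive and lies in $L^r$ whenever $0\le1-\frac1r<\frac2D$.

Suppose that $Q\in L^q$ with $q\ge p+1$. Young's inequality, applied to $Q=GQ^p$, lowers $1/q$ by any amount less than $\frac2D-\frac{p-1}{p+1}$, and this number is positive. After finitely many steps $Q\in L^\infty$. It follows that $Q$ is uniformly continuous and positive, and that it tends to zero at infinity.

The function $f(t)=t^p$ has a $C^k$ extension to $\R$. It therefore maps $H^\sigma\cap L^\infty$ into $H^\sigma$ for $0\le\sigma\le k$; see \cite[Chapter 5]{RS}. Since $G$ gains $2\min_is_i$ derivatives, $Q\in H^k$.

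\emph{Symmetry.} Translate a maximum point of $Q$ to the origin. Let $e$ be a unit vector in one block. Put $\Sigma_\lambda=\{z\cdot e>\lambda\}$, let $\sigma_\lambda$ be the reflection in $\partial\Sigma_\lambda$, and set
$$w_\lambda=Q-Q\circ\sigma_\lambda,\qquad\Omega_\lambda=\{z\in\Sigma_\lambda:w_\lambda(z)>0\}.$$
On functions that are odd under $\sigma_\lambda$, the operator $G$ acts through a kernel on $\Sigma_\lambda\times\Sigma_\lambda$ that is strictly positive and bounded by the kernel of $G$. Applying this to $w_\lambda=G(Q^p-Q^p\circ\sigma_\lambda)$ gives two facts.
\begin{enumerate}
\item[(a)] We have $\|w_\lambda\|_{L^{p+1}(\Omega_\lambda)}\le C\|Q\|_{L^{p+1}(\Omega_\lambda)}^{p-1}\|w_\lambda\|_{L^{p+1}(\Omega_\lambda)}$. So either $\Omega_\lambda=\emptyset$ or $\|Q\|_{L^{p+1}(\Omega_\lambda)}\ge c>0$.
\item[(b)] If $\Omega_\lambda=\emptyset$, then either $w_\lambda\equiv0$ or $w_\lambda<0$ throughout $\Sigma_\lambda$.
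\end{enumerate}
By (a), $\Omega_\lambda$ is empty for large $\lambda$. Let $\lambda_0\ge0$ be minimal such that $\Omega_\lambda=\emptyset$ for all $\lambda\ge\lambda_0$, and suppose that $\lambda_0>0$.

If $w_{\lambda_0}<0$ in $\Sigma_{\lambda_0}$, then $\one_{\Omega_\lambda}\to0$ almost everywhere as $\lambda\to\lambda_0$. By (a), this contradicts the minimality of $\lambda_0$.

If $w_{\lambda_0}\equiv0$, then $2\lambda_0e$ is a maximum point of $Q$. By (b), $w_\lambda\equiv0$ also for $\lambda_0<\lambda<2\lambda_0$. Then $Q$ is periodic, which is impossible.

So $\lambda_0=0$ for every $e$, and (i) follows.

\emph{Odd sectors.} For a nonempty set $I\subset\{1,\dots,k\}$, let $x_{i,1}$ denote the first coordinate of $x_i$ and put
$$\partial_I=\prod_{i\in I}\Big(-\frac\partial{\partial x_{i,1}}\Big),\qquad O_I=\{z:x_{i,1}>0\text{ for all }i\in I\}.$$
We identify functions that are odd in each $x_{i,1}$, $i\in I$, with functions on $O_I$. The restriction $G_I$ of $G$ to these functions has a strictly positive kernel. Indeed, in $e^{-tA}$ each factor with $i\in I$ is replaced by the positive difference between a heat kernel and its reflection.

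The operator $K_I=\sqrt{f'(Q)}\,G_I\sqrt{f'(Q)}$ is compact and has a positive kernel. The nonnegative function $\sqrt{f'(Q)}\,\partial_{\{i\}}Q$ is an eigenfunction of $K_{\{i\}}$ with eigenvalue one. By the Perron--Frobenius theorem, this is the largest eigenvalue, it is simple, and $\partial_{\{i\}}Q>0$ almost everywhere in $O_{\{i\}}$. The Birman--Schwinger principle and rotation invariance now give (ii).

If $|I|\ge2$, then $\|K_I\|<1$. To see this, pick $i\in I$ and extend the positive principal eigenfunction of $K_I$ evenly, instead of oddly, in $x_{j,1}$ for $j\in I\setminus\{i\}$. The corresponding differences of heat kernels become sums, so the Rayleigh quotient strictly increases. The new quotient is at most $\|K_{\{i\}}\|=1$.

\emph{Box mixtures.} We claim that $\partial_IQ>0$ almost everywhere in $O_I$, and argue by induction on $|I|$. For $|I|\ge2$ the chain rule gives
$$\partial_IQ=G_I\big(f'(Q)\,\partial_IQ+S_I\big),\qquad S_I=\sum_{\mathcal P}f^{(|\mathcal P|)}(Q)\prod_{I'\in\mathcal P}\partial_{I'}Q,$$
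where $\mathcal P$ runs over the partitions of $I$ into at least two sets. Since $Q\in H^k\cap L^\infty$, the Gagliardo--Nirenberg inequality gives $S_I\in L^2$. By the induction hypothesis and $p\ge k$, we have $S_I>0$ almost everywhere in $O_I$. Therefore
$$\sqrt{f'(Q)}\,\partial_IQ=\sum_{j\ge0}K_I^j\,\sqrt{f'(Q)}\,G_IS_I>0,$$
which proves the claim.

Now let $\Phi$ be as in (iii), and write $\Phi(Q,Q_\lambda)=v(|x_1|,\dots,|x_k|)$. By the claim and the chain rule,
$$\nu=(-1)^k\partial_{r_1}\cdots\partial_{r_k}v$$
is locally integrable and positive almost everywhere on $(0,\infty)^k$. Its integral over $\prod_i(r_i,R)$ is the alternating sum of the values of $v$ at the vertices. Since $v$ vanishes at infinity, letting $R\to\infty$ gives
$$v(r)=\int_{\{a_i>r_i\text{ for all }i\}}\nu(a)\,da .$$
The total mass of $\nu$ is $v(0)<\infty$. This proves (iii).
\end{proof}

\begin{thebibliography}{99}
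\bibitem{AA} B. Aceit\'on, S. Alarc\'on, \emph{Uniqueness, nondegeneracy and sharp radial coercivity for mixed-dispersion Schr\"odinger equations}, arXiv:2612.38499.
\bibitem{Al} J. P. Albert, \emph{Positivity properties and stability of solitary-wave solutions of model equations for long waves}, Comm. Partial Differential Equations 17 (1992).
\bibitem{BIK} Y. Bahri, S. Ibrahim, H. Kikuchi, \emph{Remarks on solitary waves and Cauchy problem for half-wave-Schr\"odinger equations}, arXiv:1810.01385.
\bibitem{CLO} W. Chen, C. Li, B. Ou, \emph{Classification of solutions for an integral equation}, Comm. Pure Appl. Math. 59 (2006).
\bibitem{EP} A. Esfahani, A. Pastor, \emph{Sharp constant of an anisotropic Gagliardo--Nirenberg-type inequality and applications}, arXiv:1702.06222.
\bibitem{EPB} A. Esfahani, A. Pastor, J. L. Bona, \emph{Stability and decay properties of solitary wave solutions for the generalized BO-ZK equation}, arXiv:0909.2020.
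\bibitem{FW} M. M. Fall, T. Weth, \emph{Nondegeneracy properties and uniqueness of positive solutions to a class of fractional semilinear equations}, arXiv:2310.10577.
\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn, J. Ginibre, \emph{Correlation inequalities on some partially ordered sets}, Comm. Math. Phys. 22 (1971).
\bibitem{FL} R. L. Frank, E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013).
\bibitem{FLS} R. L. Frank, E. Lenzmann, L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016).
\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Adv. in Math. Suppl. Stud. 7A (1981).
\bibitem{GHS} T. Gou, H. Hajaiej, A. G. Stefanov, \emph{On the solitary waves for anisotropic nonlinear Schr\"odinger models on the plane}, arXiv:2303.03312.
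\bibitem{Gr} R. B. Griffiths, \emph{Correlations in Ising ferromagnets I}, J. Math. Phys. 8 (1967).
\bibitem{JZZ} Y. Jiang, X. Zeng, H.-S. Zhou, \emph{Uniqueness and nondegeneracy of positive solutions for a class of fractional Schr\"odinger equations in $\R$}, arXiv:2611.20376.
\bibitem{KM} S. Karlin, J. McGregor, \emph{Coincidence probabilities}, Pacific J. Math. 9 (1959).
\bibitem{KR} S. Karlin, Y. Rinott, \emph{Classes of orderings of measures and related correlation inequalities I}, J. Multivariate Anal. 10 (1980).
\bibitem{KMS} A. Koldobsky, S. J. Montgomery-Smith, \emph{Inequalities of correlation type for symmetric stable random vectors}, arXiv:math/9503212.
\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989).
\bibitem{Le} A. Legrand, \emph{Some FKG inequalities for stochastic processes}, arXiv:2407.13871.
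\bibitem{RS} T. Runst, W. Sickel, \emph{Sobolev Spaces of Fractional Order, Nemytskij Operators, and Nonlinear Partial Differential Equations}, de Gruyter, 1996.
\bibitem{SS} M. Shaked, J. G. Shanthikumar, \emph{Stochastic Orders}, Springer, 2007.
\end{thebibliography}

\end{document}
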